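\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\mms}{\mathrm{MMS}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cat}{\mathrm{Cat}}

\title{Almost-MMS allocations with asymptotically optimal loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho_n$ be the largest $\rho$ such that every instance with indivisible goods and $n$ additive agents has an allocation giving each agent a $\rho$-fraction of her maximin share (MMS). Feige and Grinberg proved that the loss tends to zero if a constant fraction of the agents may be left out, and conjectured that $\rho_n$ itself tends to $1$. The conjecture has since been confirmed, and the known bounds are
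\[
\Omega\Big(\frac{1}{\log n}\Big)\le 1-\rho_n\le O\Big(\frac{\log\log n}{\sqrt{\log n}}\Big).
\]
We close this gap. Every instance with $n$ additive agents and any number of goods has a $(1-O(1/\log n))$-MMS allocation, so $1-\rho_n=\Theta(1/\log n)$.
\end{abstract}

\section{Introduction}

A set $M$ of $m$ indivisible goods is to be divided among the agents $N=[n]$. Agent $i$ has a nonnegative additive valuation, $v_i(S)=\sum_{e\in S}v_i(e)$. An \emph{allocation} is a partition $(A_1,\dots,A_n)$ of $M$, in which $A_i$ goes to agent $i$. Our fairness benchmark is the maximin share of Budish~\cite{Bud11}.

\begin{definition}
The \textbf{maximin share} $\mms(M,v_i,n)$ is the largest $\mu$ for which $M$ can be split into $n$ parts, each worth at least $\mu$ under $v_i$. An allocation is \textbf{$\rho$-MMS} if $v_i(A_i)\ge\rho\cdot\mms(M,v_i,n)$ for all $i$. We write $\rho_n$ for the best ratio that can be guaranteed in all instances with $n$ agents.
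\end{definition}

\subsection{Our results in context}

Exact MMS allocations may fail to exist~\cite{KPW18}. Feige and Grinberg~\cite{FG26a} conjectured that nevertheless $\rho_n\to1$, and proved a version with \emph{agent redundancy}: for fixed $\zeta>0$ and large $n$, among any $(1+\zeta)n$ agents there are $n$ who can each be given a $(1-o(1))$-fraction of $\mms(M,v_i,n)$. To bring the loss down to $O(1/q)$, their proof uses $2^{O(q^6\log q/\zeta)}$ agents.

The conjecture was then proved independently by Feige and Grinberg~\cite{FG26b} and by Lin, Liu, Tao, Wu and Zhang~\cite{LLT26}. Their bounds on $1-\rho_n$ are $O(\log\log n/\sqrt{\log n})$ and $O((\log\log n/\log n)^{1/8})$, respectively. In the other direction, Feige and Grinberg~\cite{FG26c} showed that $1-\rho_n\ge 1/(96\log n)$ for all sufficiently large $n$. That paper raises the question of the optimal rate, and announces, without stating them, stronger positive bounds for a future revision of~\cite{FG26b}.

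We show that the negative result is tight up to a constant factor.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that, for all $n\ge2$, every instance with $n$ additive agents has a $(1-C_0/\log n)$-MMS allocation. Together with~\cite{FG26c}, this gives $1-\rho_n=\Theta(1/\log n)$.
\end{theorem}

Thus the number of agents beyond which $(1-1/q)$-MMS allocations always exist is $2^{\Theta(q)}$. The theorem also strengthens the redundancy result of~\cite{FG26a}. Any amount of redundancy is allowed, including none, and the loss is governed by the size of the whole pool.

\begin{corollary}\label{cor:red}
Let $1\le n\le d$ and $d\ge2$. Among any $d$ additive agents there are $n$ who can simultaneously be given at least $(1-C_0/\log d)\cdot\mms(M,v_i,n)$ each.
\end{corollary}

\subsection{Overview of our proof}

We aim at a loss of $O(1/q)$, where $q$ is a small multiple of $\log n$. Hence a counting argument may cost a factor of $e^{O(q)}$, but not $q^{\Omega(q)}$. We may assume that all agents rank the items in the same order. A bundle can then be read as a list of deadlines, and a family of such lists is feasible when no prefix of the order is overloaded. Linear programming serves all but $O(\log^2n)$ agents~\cite{FG26a}, and the difficulty is to serve the rest.

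{\bf Prices.} If the linear program has a little slack, the remaining agents are served from the leftovers. Otherwise, duality gives item prices under which almost every bundle of almost every agent is nearly a cheapest acceptable one.

{\bf Few breakpoints.} Geometric rounding of values creates about $q\log q$ classes of items, which is too many. We show that nearly cheapest bundles are rigid enough for $O(q)$ classes to suffice. Few of these classes consist of cheap items, so the relevant integer vectors number only $e^{O(q)}$.

{\bf Popular requests.} The class boundaries of an agent carry up to $q\log n$ bits, so we cannot expect two agents to share them. Instead, we construct $n$ jointly feasible requests, each of which \emph{separately} is acceptable to $n^{0.98}$ agents. We arrange for each bundle to be a union of $O(q^{3/4})$ intervals. After deadlines are advanced to a common grid, only $n^{o(1)}$ different requests remain, and so a typical agent has only popular ones. Advancing deadlines overloads some prefixes. To make room, we replace a small sample of one agent's requests by samples from other agents, whose boundaries lie elsewhere. This exchange must not overload the boundaries that the agents have in common. We align these at total cost $e^{O(q)}$, using Catalan numbers to amortize the cost.

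{\bf Serving all agents.} Each agent draws a random bundle from her own partition. The Steinitz lemma lets us substitute these draws for all but $n^{0.7}$ of the popular requests. An agent who is still unserved takes the draw of another agent, who moves to one of the remaining requests.

\subsection{Related work}

The best ratio known for all $n$ is $7/9$~\cite{HZ25}. Before~\cite{FG26c}, the bounds $1-\rho_n\ge n^{-4}$ and $1-\rho_n=\Omega(1/\log^2n)$ were obtained in~\cite{FST21} and~\cite{EG26a}. Allocations giving almost all agents their full share are studied in~\cite{EG26b,FG26a}.

Our proof uses several earlier ideas. Prefix loads, the rounding theorem quoted below, the treatment of fractional tails and the use of a supplier agent come from~\cite{FG26a}. The dichotomy between slack and prices, and the common prefix of valuable items that the prices define, appear in~\cite{LLT26}. Exchanging blocks of bundles with equal item counts, and giving leftover agents bundles from another agent's partition, are ideas of~\cite{FG26b}. Our two facts about integer vectors are weighted versions of arguments of Eisenbrand and Shmonin~\cite{ES06} and of Eisenbrand and Weismantel~\cite{EW20}. The forest rounding in Appendix~\ref{app:normal} follows the method of Lenstra, Shmoys and Tardos~\cite{LST90}. The main new ingredients are the bound on the number of classes (Lemma~\ref{lem:classes}) and the construction of popular requests (Theorem~\ref{thm:popular}).

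\subsection{Technical details}

Section~\ref{sec:prices} sets up the prices. Section~\ref{sec:few} describes a typical agent using $O(q)$ breakpoints, and Section~\ref{sec:popular} constructs the popular requests. Theorem~\ref{thm:main} is completed in Section~\ref{sec:all}, and Corollary~\ref{cor:red} is derived in Section~\ref{sec:end}. The appendices prove the normalization lemma and the facts about integer vectors.

\section{Profiles and prices}\label{sec:prices}

By enlarging $C_0$, it is enough to prove the following.

\begin{theorem}[Theorem~\ref{thm:main} restated]\label{thm:restated}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$. Let $q$ be the largest fourth power not exceeding $c\ln n$, and let $\eps=1/q$. Then every instance with $n$ agents has a $(1-8\eps)$-MMS allocation.
\end{theorem}

The constants in $O(\cdot)$ are absolute and do not depend on $c$. We take $n$ large in terms of $c$, so in particular $\log n\le q^2$. We choose $c$ so small that each of the finitely many factors $e^{O(q)}$ in the proof is at most $n^{0.01}$.

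Call a quantity \textbf{modest} if it is at most $\exp((\ln q)^{O(1)})$. Fixed powers of $q$ and of $\log n$ are modest. A modest quantity raised to the power $O(q^{3/4})$ is $n^{o(1)}$.

\begin{lemma}[Normalization]\label{lem:normal}
It suffices to give every agent value at least $1-8\eps$ in instances with $M=[m]$ that satisfy the following.
\begin{enumerate}[label=(\roman*),nosep]
\item $m\le2nq+1$, and every agent has $1\ge v_i(1)\ge\dots\ge v_i(m)$ and $v_i(M)=n$.
\item Every agent has $n$ pairwise disjoint sets of items, called her \textbf{bundles}. Each is worth between $1-2\eps$ and $2$ to her, and is a union of at most $4q^{3/4}$ intervals of $M$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:normal}. We assume (i) and (ii) from now on.

\subsection{Profiles}

\begin{definition}
A \textbf{profile} is a finite multiset $\pi$ of elements of $M$, and $v_i(\pi)$ is computed with multiplicities. Its \textbf{load} $\Pp(\pi,\ell)$ is the number of its elements that are at most $\ell$. The load of a family of profiles is the sum of their loads. A set of items \textbf{realizes} $\pi$ if there is a bijection from $\pi$ to the set that maps each element to an item at the same or an earlier position.
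\end{definition}

A set realizing $\pi$ is worth at least $v_i(\pi)$ to every agent $i$. With $v_i(m+1)=0$, summation by parts gives
\begin{equation}\label{eq:abel}
v_i(\pi)=\sum_{\ell=1}^m\Pp(\pi,\ell)\,\big(v_i(\ell)-v_i(\ell+1)\big).
\end{equation}

\begin{lemma}\label{lem:hall}
If $\Pp(\Pi,\ell)\le|X\cap[\ell]|$ for all $\ell$, then the profiles in $\Pi$ are realized by disjoint subsets of $X$.
\end{lemma}
\begin{proof}
Map the $k$-th earliest element occurring in $\Pi$ to the $k$-th earliest item of $X$.
\end{proof}

\begin{theorem}[{\cite[Theorem 2.2]{FG26a}}]\label{thm:round}
Suppose each agent has a probability distribution over profiles with at most $D$ elements, and the supports have total size $X\ge2$. Then all but $O(\log X\cdot\log(DX))$ agents can each be given a profile, of the same value to her as some profile in her support, so that at every $\ell$ the total load is at most the expected total load.
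\end{theorem}

This is the cited theorem with all items declared head items. There a profile is recorded by its positive values, and each value is charged to the last item having it, which can only lower the loads.

\subsection{Prices}

A profile is \textbf{acceptable} to $i$ if it has at most $qm$ elements and $v_i(\pi)\ge1-8\eps$. The next lemma is a variant of the dichotomy in~\cite{LLT26}.

\begin{lemma}[Prices]\label{lem:prices}
For some $g=O(\log^2n)$, either there is an allocation giving all agents value at least $1-8\eps$, or there are prices $p(1)\ge\dots\ge p(m)\ge0$ with $p(M)=n$ such that the numbers
\[
y_i:=\min\{p(\pi):\pi\text{ is acceptable to }i\}
\]
satisfy $y_i\le1$ and $\sum_i(1-y_i)\le g$.
\end{lemma}
\begin{proof}
Let $g$ be twice the number of agents that Theorem~\ref{thm:round} may lose when $D=qm$ and $X\le n+m$, and put $\theta=1-g/n$. Consider the linear system asking for a distribution over acceptable profiles for each agent, with expected total load at most $\theta\ell$ at each $\ell$.

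Suppose it is feasible. A vertex has at most $n+m$ positive entries, and we round it by Theorem~\ref{thm:round}. The set $F=\{\lceil k/\theta\rceil:k\ge1\}\cap M$ has $|F\cap[\ell]|=\lfloor\theta\ell\rfloor$, so the chosen profiles can be realized inside $F$. By~\eqref{eq:abel}, $M\setminus F$ is worth at least $g$ to everyone. Fill a bag from $M\setminus F$ until some unserved agent values it at $1$ or more, give it to her, and repeat. Each bag is worth less than $2$ to all agents still unserved, so the at most $g/2$ remaining agents are all served.

Suppose it is infeasible. By Farkas' lemma there are $w_\ell\ge0$ such that the prices $p(e)=\sum_{\ell\ge e}w_\ell$ satisfy $\sum_iy_i>\theta\,p(M)$. Scale them so that $p(M)=n$. Each agent has $n$ disjoint acceptable bundles, so $y_i\le1$.
\end{proof}

From now on we assume the second alternative. If $y_i\ge2/3$ and $S$ is a set with $\eps\le v_i(S)\le1$, then $\lceil1/v_i(S)\rceil$ copies of $S$ form an acceptable profile. Hence
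\begin{equation}\label{eq:pv}
p(S)\ge v_i(S)/3 .
\end{equation}

\begin{definition}
The \textbf{head} is $H=[h]=\{e:p(e)\ge\eps/3\}$, and the \textbf{tail} is $C=M\setminus H$. Agent $i$ is \textbf{standard} if $y_i\ge1-2g/n$. Put
\[
L=\lceil\ln^3q\rceil,\qquad\delta=q^{-3(L+2)}.
\]
A bundle $B$ of agent $i$ is \textbf{tight} if $y_i\ge2/3$ and $p(B)\le y_i+\delta$. The \textbf{core} of a tight bundle is $\{e\in B:v_i(e)>\eps\}$.
\end{definition}

At least $n/2$ agents are standard, and by~\eqref{eq:pv} a standard agent values each tail item below $\eps$. Note that $1/\delta$ is modest.

\begin{lemma}\label{lem:core}
Agent $i$ has at most $n(1-y_i)/\delta$ bundles that are not tight. Each of her cores lies in the head, has at most $2q$ items, is worth at least $1-3\eps$ to her, and has price between $y_i$ and $y_i+\delta\le2$.
\end{lemma}
\begin{proof}
The first claim is trivial if $y_i<2/3$. Otherwise it holds because the nonnegative numbers $p(B)-y_i$ sum to at most $n(1-y_i)$.

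Let $B$ be tight. If its items outside the core were worth at least $\eps$ in total, some set $S$ of them would have $\eps\le v_i(S)\le2\eps$. Then $B\setminus S$ would be acceptable and would cost at most $y_i+\delta-\eps/3<y_i$, which is impossible. So the core is worth at least $1-3\eps$. The other claims follow from~\eqref{eq:pv}, $v_i(B)\le2$, and the definition of $y_i$.
\end{proof}

Call a set \textbf{light} if its price is at most $2$.

\begin{lemma}\label{lem:count}
Let $B_1,\dots,B_{n-D}$ be disjoint sets with $\sum_k\max\{0,1-p(B_k)\}\le2g$. At most $D+2g$ of them are not light, and at most $6q(D+2g)$ head items lie outside the light ones.
\end{lemma}
\begin{proof}
We have $\sum_k\min\{1,p(B_k)\}\ge n-D-2g$ and $p(M)=n$, which gives the first claim. Therefore the light sets cost at least $n-2(D+2g)$ in total. Each head item costs at least $\eps/3$.
\end{proof}

\section{Few breakpoints}\label{sec:few}

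\subsection{Rounding the cores}

\begin{lemma}[Few classes]\label{lem:classes}
For every standard agent there are \textbf{breakpoints} $0=b_0<b_1<\dots<b_T\le h$ such that $p(b_j)\le2$ for $j\ge1$ and
\begin{equation}\label{eq:small}
\sum_{j=1}^T\ln\frac4{p(b_j)}=O(q).
\end{equation}
Her cores lie in $[b_T]$, and moving each item to the first breakpoint at or after it lowers her value for any core by at most $4\eps$. In particular, $T=O(q)$.
\end{lemma}
\begin{proof}
Write $v$ for her valuation and $U$ for the union of her cores. A core $B$ costs at most $\delta$ more than her cheapest acceptable profile. So if $e<f$ are in $U$ and $v(f)\ge v(e)-\eps$, then replacing $e$ by $f$ in its core shows that
\begin{equation}\label{eq:flat}
p(f)\ge p(e)-\delta .
\end{equation}

{\bf Components.} For $0\le r\le L$ let $\Delta_r=q^{-3(r+1)}$. Cut $U$ between any two consecutive elements whose prices differ by more than $\Delta_r$, and call the pieces \emph{$r$-components}. Split an $r$-component according to the value ranges $(k\eps,(k+1)\eps]$ and apply~\eqref{eq:flat}. This shows that prices in it differ by at most $q(\delta+\Delta_r)\le2q\Delta_r$.

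For an $r$-component $F$, let $\alpha_F$ be the value of its first item. Let $\alpha'_F$ be the value of the first item of the next $r$-component, or $0$ if there is none, and put $\gamma_F=\alpha_F-\alpha'_F$. By~\eqref{eq:flat} and the definition of a core, $\gamma_F>\eps$. The intervals $(\alpha'_F,\alpha_F]$ partition a subinterval of $(0,1]$, and this partition is refined as $r$ grows.

Fix $r<L$. For $e\in U$, let $F(e)$ be its $(r+1)$-component, let $S(e)$ be its $r$-component, and put $\phi(e)=\alpha_{F(e)}-v(e)$. We claim that for every core $B$ and every $f\in B$,
\begin{equation}\label{eq:rigid}
\sum_{e\in B}\phi(e)<\gamma_{S(f)}.
\end{equation}
Replace each $e\in B\setminus\{f\}$ by the first item of $F(e)$. Replace $f$ by the first item of the $r$-component after $S(f)$, or delete $f$ if there is no such component. In either case the change at $f$ saves more than $\Delta_r$. So the price changes by at most $4q^2\Delta_{r+1}-\Delta_r<-\delta$. The new profile is therefore not acceptable, and its value is less than $v(B)$. This means that $\sum_{e\ne f}\phi(e)<v(f)-\alpha'_{S(f)}$. Adding $\phi(f)$ gives~\eqref{eq:rigid}.

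{\bf Classes.} Put $w(e)=\alpha_{F(e)}+\phi(e)/\gamma_{S(e)}$. By~\eqref{eq:rigid}, both $\sum_{e\in B}\phi(e)$ and $\sum_{e\in B}\phi(e)/\gamma_{S(e)}$ are at most $1$. Hence $\sum_{e\in B}w(e)\le v(B)+2\le4$.

Divide each $(r+1)$-component $F$ into classes greedily. A class begins at the first uncovered item $e$ and contains all items $f\ge e$ of $F$ with $v(f)\ge v(e)-\eps w(e)$. The breakpoints are the last items of the classes. Since $w$ is nondecreasing along $F$, an item $f$ loses at most $\eps w(f)$ when moved to its breakpoint. A core thus loses at most $4\eps$. Breakpoints belong to cores, so they lie in the head and cost at most $2$.

{\bf Counting.} Let $S$ be the $r$-component containing $F$. From the first item of one class of $F$ to that of the next, $\phi$ grows by at least $\eps\alpha_F$, and $w$ grows by a factor of at least $1+\eps/\gamma_S$. On $F$ we have $0\le\phi<\gamma_F$ and $\alpha_F\le w\le2$. So the number of classes in $F$ is
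\begin{equation}\label{eq:twobounds}
O\Big(q\cdot\min\Big\{\frac{\gamma_F}{\alpha_F},\ \gamma_S\ln\frac2{\alpha_F}\Big\}\Big).
\end{equation}
By~\eqref{eq:pv}, every item of $F$ costs at least $\alpha_F/3-2q\Delta_{r+1}\ge\alpha_F/4$. Each class therefore contributes at most $\ln(16/\alpha_F)$ to~\eqref{eq:small}.

Call $F$ \emph{stable} if $\gamma_S\le2\gamma_F$. By the second bound in~\eqref{eq:twobounds}, the stable components contribute at most
\[
O(q)\sum_F\gamma_F\ln^2\frac{16}{\alpha_F}\le O(q)\int_0^1\ln^2\frac{16}x\,dx=O(q).
\]
By the first bound, the unstable components contribute $O(q\ln q)\sum_{F\text{ unstable}}\gamma_F/\alpha_F$. Now
\[
\frac{\gamma_F}{\alpha_F}\le\int_{\alpha'_F}^{\alpha_F}\frac{dx}{\max\{x,\eps\}}.
\]
The interval containing a fixed $x$ always has length in $(\eps,1]$. So $x$ lies in the interval of an unstable component for at most $\log_2q$ values of $r$. Summed over all $r<L$, the quantities $\sum_{F\text{ unstable}}\gamma_F/\alpha_F$ total at most $(1+\ln q)\log_2q$. As $L\ge\ln^3q$, one of them is $O(1/\ln q)$. That choice of $r$ gives~\eqref{eq:small}.
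\end{proof}

\subsection{The requests of a standard agent}

Bound~\eqref{eq:small} is used through the following lemma, proved in Appendix~\ref{app:lattice}.

\begin{lemma}[Integer vectors]\label{lem:lattice}
Let $\omega_1,\dots,\omega_T\in(0,2]$, let $W=\sum_j\ln(4/\omega_j)$, and put $\|z\|=\sum_j\omega_j|z_j|$. Let $\mathcal V$ and $\mathcal V'$ be finite multisets of vectors in $\Z^T$ of norm at most $2$.
\begin{enumerate}[label=(\alph*),nosep]
\item Some multiset with the same size and sum as $\mathcal V$ uses only $O(W)$ distinct vectors, all of which occur in $\mathcal V$.
\item Suppose the sizes of $\mathcal V$ and $\mathcal V'$ differ by at most $D$, and their sums are within $\ell_1$-distance $D$. Then they have sub-multisets of equal size and equal sum that omit at most $(D+1)e^{O(W)}$ vectors.
\end{enumerate}
\end{lemma}

\begin{definition}
A \textbf{request} is a pair $(\pi,\beta)$, consisting of a profile $\pi$ of head items and a fraction $\beta\in[0,1]$ of the tail. It is worth $v_i(\pi)+\beta v_i(C)$ to agent $i$. Its elements and its load are those of $\pi$.
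\end{definition}

For a standard agent $a$, write $b_{a,j}$ for her breakpoints and $I_{a,j}=(b_{a,j-1},b_{a,j}]$. Let $\sigma_a(\ell)$ be the distance from $\ell$ to her last breakpoint at or before $\ell$, counting $b_{a,0}=0$.

\begin{lemma}\label{lem:system}
There is a modest integer $G\ge q^4$ such that the following holds for each standard agent $a$. At most $G$ head items lie outside her cores. She has $n$ requests, each worth at least $1-7\eps$ to her, which form a \textbf{regular} multiset $Z_a$ and an \textbf{exceptional} multiset $E_a$ with these properties.
\begin{enumerate}[label=(\alph*),nosep]
\item A regular request has $\beta=0$ and price at most $2$. It consists of at most $2q$ breakpoints, at most $8q^{3/4}$ of them distinct. There are $O(q)$ distinct regular requests.
\item The breakpoint $b_{a,j}$ occurs at most $|I_{a,j}|$ times in $Z_a$, and these shortfalls sum to at most $G$.
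\item There are at most $G$ exceptional requests, with at most $G$ elements in total. Each of their profiles is a union of at most $4q^{3/4}$ intervals. Their tail fractions sum to at most $1-\eps$, and come from a fixed set of modest size.
\item $\Pp(Z_a\cup E_a,\ell)\le\min\{\ell,\ \ell-\sigma_a(\ell)+G\}$ for all $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a bundle regular if it is tight and its core contains no whole interval $I_{a,j}$. At most $2g/\delta+T$ bundles are not regular. By Lemmas~\ref{lem:core} and~\ref{lem:count}, only a modest number of head items lie outside the cores of regular bundles. Let $G$ bound both numbers.

Move the items of each regular core to their breakpoints. The resulting profile is worth at least $1-7\eps$. The core is a union of at most $4q^{3/4}$ intervals, and each of them meets at most two of the $I_{a,j}$. So the profile has at most $8q^{3/4}$ distinct elements. View these profiles as vectors of multiplicities and apply Lemma~\ref{lem:lattice}(a) with $\omega_j=p(b_{a,j})$. This yields $Z_a$ without changing the number of profiles or the total load. Parts (a) and (b) follow.

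For any other bundle $B$, let $\beta_B=v_a(B\cap C)/v_a(C)$, with $0/0=0$, and form the request $(B\cap H,\beta)$. Here $\beta=0$ if $\beta_B<\eps/n$. Otherwise $\beta$ is the largest integer power of $1-\eps$ not exceeding $(1-\eps)\beta_B$. This loses at most $4\eps$ in value and leaves $O(q\log n)$ possibilities for $\beta$, proving (c).

The bundles are disjoint and items were only moved later, so the load is at most $\ell$. The second bound in (d) follows from (b) and (c).
\end{proof}

\section{Popular requests}\label{sec:popular}

\begin{theorem}[Popular requests]\label{thm:popular}
There is a family $\Pi$ of $n$ requests, split into parts $\Pi_0,\Pi_1,\dots,\Pi_q$, with the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item $\Pp(\Pi,\ell)\le\ell$ for all $\ell\le h$, and the tail fractions sum to at most $1-\eps$.
\item Each request is worth at least $1-7\eps$ to at least $n^{0.98}$ standard agents.
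\item $\Pi_0$ has a modest number of requests and a modest number of elements.
\item $\Pi_1,\dots,\Pi_q$ have equal sizes. Their requests have $\beta=0$ and at most $2q$ elements. For $k\ge1$ and $\ell\le h$ we have $\Pp(\Pi_k,\ell)\le\ell/q+q^3$. The distinct elements $e$ occurring in $\Pi_k$ satisfy $\sum_e\ln(4/\min\{2,p(e)\})=O(q)$.
\end{enumerate}
\end{theorem}

For a multiset $Z$ and a number $\eta>0$, let $\lfloor\eta Z\rfloor$ be obtained by changing each multiplicity $\mu$ to $\lfloor\eta\mu\rfloor$.

\subsection{Samples and signatures}

Consider the scales $\eta=q^{-5\kappa}/G$ for $1\le\kappa\le\lceil\ln q\rceil$. For each of them $1/\eta$ is modest. A given interval $I$ satisfies $1\le\eta|I|\le q^4$ at no more than one scale. So each standard agent $a$ can choose a scale at which this happens for at most $T/\ln q$ of her intervals. Her \textbf{sample} is $S_a=\lfloor\eta Z_a\rfloor$. For $0\le j\le T$ define
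\[
x_{a,j}=\eta\,b_{a,j},\qquad Y_{a,j}=\Pp(S_a,b_{a,j}),\qquad R_{a,j}=x_{a,j}-Y_{a,j}.
\]
We call the $x_{a,j}$ her \emph{points}. By Lemma~\ref{lem:system}(b), the increments $r_j=R_{a,j}-R_{a,j-1}$ are nonnegative, so
\begin{equation}\label{eq:lip}
0\le Y_{a,j'}-Y_{a,j}\le x_{a,j'}-x_{a,j}\qquad(j\le j').
\end{equation}
The floors discard less than one copy of each of $O(q)$ requests, and each request costs at most $2$. Hence
\begin{equation}\label{eq:resid}
\sum_jp(b_{a,j})\,r_j\le2\eta G+O(q)=O(q).
\end{equation}
Head prices are at least $\eps/3$, so $R_{a,T}=O(q^2)$, and we may assume $R_{a,T}+2\le q^3$. In particular,
\begin{equation}\label{eq:sample}
\eta(\ell-\sigma_a(\ell))-q^3\le\Pp(S_a,\ell)\le\eta(\ell-\sigma_a(\ell)).
\end{equation}

\begin{definition}
The \textbf{signature} of $a$ consists of $\kappa$, $T$, $|S_a|$ and, for $1\le j\le T$, the numbers
\[
d_j=\lfloor2R_{a,j}\rfloor-\lfloor2R_{a,j-1}\rfloor,\qquad
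\lambda_j=\begin{cases}\lfloor\eta|I_{a,j}|\rfloor&\text{if }\eta|I_{a,j}|\le q^4,\\ \infty&\text{otherwise.}\end{cases}
\]
\end{definition}

\begin{lemma}\label{lem:signature}
Every signature satisfies $\sum_j\ln(2+d_j)=O(q)$, and there are $e^{O(q)}$ signatures.
\end{lemma}
\begin{proof}
With $\omega_j=p(b_{a,j})\le2$ we have $2+d_j\le3+2r_j\le(4/\omega_j)(2+\omega_jr_j)$. So~\eqref{eq:small} and~\eqref{eq:resid} give the first claim. Since $\sum_{d\ge0}(2+d)^{-2}<1$, at most $e^{2s}$ sequences of a given length have $\sum_j\ln(2+d_j)\le s$.

By the choice of scale, at most $T/\ln q$ of the $\lambda_j$ differ from $0$ and $\infty$. So there are at most $3^T(q^4)^{T/\ln q}=e^{O(q)}$ sequences $(\lambda_j)$. Finally, $\eta(n-G)-O(q)\le|S_a|\le\eta n$, so $|S_a|$ takes $O(q)$ values for each $\kappa$.
\end{proof}

\subsection{Aligning the breakpoints}

The next lemma provides many agents whose samples can, on average, be substituted for one another.

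\begin{lemma}[Alignment]\label{lem:align}
There is a set $A$ of at least $n^{0.99}$ standard agents with a common signature and the following property. Let $a\in A$, let $0\le j\le T$, and put $x=x_{a,j}+1/4$. For $u\in A$, let $j(u)$ be the largest index with $x_{u,j(u)}\le x$, and put $D_u=Y_{u,j(u)}-Y_{a,j}$. Then there is $\xi\ge0$ such that $D_u\le\xi$ for all $u\in A$, and $D_u\le-3\xi$ for at least half of the $u\in A$.
\end{lemma}
\begin{proof}
Initially, let $A$ be a largest set of standard agents with a common signature. Cut $\{0,\dots,T\}$ between $j-1$ and $j$ whenever $\lambda_j=\infty$, and call the pieces \emph{clusters}. For a cluster $\Gamma$ put $\xi_\Gamma=1+\frac12\sum_{j\in\Gamma}d_j$, where $d_0=0$. Then $\xi_\Gamma\le q^3$.

We shrink $A$ while \emph{locating} some indices and \emph{pinning} some clusters. A located index $j$ has a \emph{window}, a real interval containing $x_{u,j}$ for all $u\in A$. For a pinned cluster $\Gamma$, the sequence $(Y_{u,j})_{j\in\Gamma}$ is the same for all $u\in A$. At the start only the index $0$ is located, with window $\{0\}$, and nothing is pinned. Apply the following steps for as long as one of them is possible.

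{\bf Locating.} Suppose a closed interval $J$ of length $4q^3$ is disjoint from all windows and contains a point of more than half of the agents in $A$. The unlocated indices form maximal runs of consecutive integers. Because each agent's points are increasing, all indices of points in $J$ belong to a single run, say of length $k$. The Catalan numbers satisfy $\sum_{i=0}^{k-1}\Cat(i)\Cat(k-1-i)=\Cat(k)$. So for some $i$, the $(i+1)$-st index $j$ of the run has $x_{u,j}\in J$ for at least a fraction
\[
\frac{\Cat(i)\Cat(k-1-i)}{2\,\Cat(k)}
\]
of $A$. Keep only these agents, and locate $j$ with window $J$.

{\bf Pinning.} Suppose $\Gamma$ is not pinned, and some closed interval of length $4\xi_\Gamma$ contains a point $x_{u,j}$ with $j\in\Gamma$ for more than half of the $u\in A$. For these agents there are $|\Gamma|$ choices of $j$. The signature determines $R_{u,j}$ to within $1/2$, so there are at most $4\xi_\Gamma+2$ choices of $Y_{u,j}$. Within $\Gamma$, each difference $Y_{u,j'}-Y_{u,j'-1}=\eta|I_{u,j'}|-r_{j'}$ has at most $3$ possible values, given $\lambda_{j'}$ and $d_{j'}$. Keep the agents with the most common sequence $(Y_{u,j'})_{j'\in\Gamma}$, and pin $\Gamma$. They form at least a fraction $1/\big(2|\Gamma|\,3^{|\Gamma|}(4\xi_\Gamma+2)\big)$ of $A$.

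{\bf The size of $A$.} There are at most $T$ locating steps. Their fractions telescope to a product of at least $2^{-T}/\Cat(T)\ge8^{-T}$. Each cluster is pinned at most once, and $\xi_\Gamma\le\prod_{j\in\Gamma}(2+d_j)$. So by Lemma~\ref{lem:signature} the pinning fractions have product $e^{-O(q)}$. At the end, $|A|\ge ne^{-O(q)}\ge n^{0.99}$.

{\bf The property.} Fix $a$ and $j$. By the definitions,
\begin{equation}\label{eq:D}
D_u=\big(R_{a,j}-R_{u,j(u)}+\tfrac14\big)-\big(x-x_{u,j(u)}\big),
\end{equation}
and the second bracket is nonnegative. There are three cases.

First, suppose the cluster of $j$ is pinned. Then $Y_{u,j}=Y_{a,j}$, so $x_{u,j}-x_{a,j}=R_{u,j}-R_{a,j}>-1/2$, and hence $x-x_{u,j}<1$. By~\eqref{eq:lip} and integrality, $Y_{u,j(u)}\le Y_{u,j}$. Take $\xi=0$.

Second, suppose $[x-4q^3,x]$ meets no window. No locating step is possible, so the second bracket in~\eqref{eq:D} is at least $4q^3$ for at least half of the agents. The first bracket is always at most $q^3$. Take $\xi=q^3$.

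In the remaining case, $[x-4q^3,x]$ meets the window of some index $j_0$. Let $\Gamma$ be the cluster of $j_0$. Every $u\in A$ has $|x_{u,j_0}-x|\le8q^3$. So her points with indices outside $\Gamma$ are at distance more than $q^4-8q^3\ge4\xi_\Gamma$ from $x$. Taking $u=a$ shows that $j\in\Gamma$, so $\Gamma$ is not pinned. For every $u$, the index $j(u)$ lies in $\Gamma$ or immediately precedes it. As the signature is common, the first bracket in~\eqref{eq:D} is at most $\xi_\Gamma$. No pinning step is possible, so at least half of the agents have no point of $\Gamma$ in $[x-4\xi_\Gamma,x]$. For them the second bracket is at least $4\xi_\Gamma$. Take $\xi=\xi_\Gamma$.
\end{proof}

From now on, $\eta$ and $T$ are the values shared by the agents of $A$.

\subsection{A common grid}

Put $K=4G/\eta$, and consider the dyadic intervals of $[2^{\lceil\log_2h\rceil}]$. Such an interval $J$ is \textbf{near} an agent if one of her breakpoints, possibly $0$, is within distance $K|J|$ of $J$. If $J$ is not near $a$, then $\sigma_a(\ell)\ge K|J|$ for all $\ell\in J$. At most
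\[
\nu:=(T+1)(\lceil\log_2h\rceil+1)(2K+3)
\]
intervals are near any one agent, and $\nu$ is modest. Call $J$ \textbf{crowded} if it is near more than a $1/(q^2\nu)$ fraction of $A$. There are at most $q^2\nu^2$ crowded intervals.

Starting from the whole range, repeatedly halve any crowded interval of length at least $2$. The final intervals are the \textbf{cells}. Their number is modest, and each cell is a singleton or is not crowded. To \textbf{advance} a request, move each of its elements to the first position of its cell. This does not lower its value to any agent.

\begin{lemma}\label{lem:rare}
All but $n^{0.98+o(1)}$ agents of $A$ have the property that each of their advanced requests is worth at least $1-7\eps$ to at least $n^{0.98}$ agents of $A$.
\end{lemma}
\begin{proof}
An advanced regular request is determined by at most $8q^{3/4}$ cells and their multiplicities. The advanced image of an interval is determined by its length, its first cell, and the number of its elements in that cell. For the intervals in an exceptional request, each of these has a modest number of possibilities, and so does the tail fraction. Thus only $n^{o(1)}$ advanced requests are possible.

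Call one \emph{rare} if fewer than $n^{0.98}$ agents of $A$ have it among their advanced requests. At most $n^{0.98+o(1)}$ agents have a rare request. Every agent values each of her own advanced requests at $1-7\eps$ or more.
\end{proof}

\subsection{Supplier and partners}

\begin{proof}[Proof of Theorem~\ref{thm:popular}]
Choose a \textbf{supplier} $u_0$ and \textbf{partners} $u_1,\dots,u_q$ independently and uniformly from $A$. With probability $1-o(1)$, all of the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item Each of $u_0,\dots,u_q$ has the property in Lemma~\ref{lem:rare}.
\item No cell of length at least $2$ is near both the supplier and a partner.
\item For each $0\le j\le T$, the numbers $D_u$ of Lemma~\ref{lem:align}, with $a=u_0$, satisfy $\sum_{k=1}^qD_{u_k}\le0$.
\end{enumerate}
Indeed, (i) holds because $|A|\ge n^{0.99}$. Given $u_0$, (ii) fails with probability at most $q\nu/(q^2\nu)=1/q$. For (iii) it suffices that, for each $j$, at least $q/4$ partners have $D_{u_k}\le-3\xi$. By Hoeffding's inequality this fails with probability at most $(T+1)e^{-q/8}$. Fix an outcome satisfying (i)--(iii), and write $\sigma_k$ for $\sigma_{u_k}$.

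Using multiset arithmetic, define
\[
\Pi'_k=\lfloor Z_{u_0}/q\rfloor-S_{u_0}+S_{u_k}\quad(1\le k\le q),\qquad
\Pi'_0=E_{u_0}+Z_{u_0}-q\lfloor Z_{u_0}/q\rfloor .
\]
These are multisets because $\eta\le1/q$. Their union $\Pi'$ arises from the supplier's requests by replacing $q$ copies of her sample with the partners' samples. All samples have the same size, so $\Pi'$ has $n$ requests. Let $\Pi_k$ and $\Pi$ be obtained by advancing all requests.

Part (b) follows from (i). Part (c) and the bound on tail fractions follow from Lemma~\ref{lem:system}. For $k\ge1$, the elements of $\Pi_k$ come from the breakpoints of two agents, and advancing does not lower prices. So~\eqref{eq:small} gives the last claim in (d). It remains to bound the loads.

{\bf Loads before advancing.} By Lemma~\ref{lem:system} and~\eqref{eq:sample}, using $q\eta\le1/2$ and $q^4\le G$,
\begin{align}
\Pp(\Pi',\ell)&\le\ell-\tfrac12\sigma_0(\ell)-\eta\sum_{k=1}^q\sigma_k(\ell)+2G,\label{eq:all}\\
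\Pp(\Pi'_k,\ell)&\le\ell/q-\eta\big(\sigma_0(\ell)+\sigma_k(\ell)\big)+q^3\qquad(k\ge1).\label{eq:part}
\end{align}
We claim that $\Pp(\Pi',\ell)\le\ell$. If $\sigma_0(\ell)\ge4G$, this follows from~\eqref{eq:all}. Otherwise, let $b_{u_0,j}$ be the supplier's last breakpoint at or before $\ell$. Since $4G\eta\le1/4$, we have $\eta\ell\le x_{u_0,j}+1/4$. Hence $\Pp(S_{u_k},\ell)-\Pp(S_{u_0},\ell)\le D_{u_k}$. By (iii), the exchange does not increase the load at $\ell$, and the claim follows from Lemma~\ref{lem:system}(d).

{\bf Loads after advancing.} Let $J$ be a cell meeting the head, and let $\ell$ be its last head position. Throughout $J\cap H$, the new load equals the old load at $\ell$. So for singleton cells the required bounds are already proved. If $|J|\ge2$, then (ii) gives $\sigma_0(\ell)+\sigma_k(\ell)\ge K|J|$ for every $k\ge1$. As $\eta K=4G$, inequalities~\eqref{eq:all} and~\eqref{eq:part} yield
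\[
\Pp(\Pi',\ell)\le\ell-|J|,\qquad\Pp(\Pi'_k,\ell)\le(\ell-|J|)/q+q^3 .
\]
Every position of $J$ exceeds $\ell-|J|$, so (a) and (d) hold on $J$.
\end{proof}

\section{Serving all agents}\label{sec:all}

We now prove Theorem~\ref{thm:restated}. Fix a family $\Pi$ as in Theorem~\ref{thm:popular}.

\subsection{Two families of sets}

We first divide the head among the parts of $\Pi$. For $\ell\le h$ put
\[
F_0(\ell)=\Pp(\Pi_0,\ell),\qquad F_k(\ell)=\max\big\{\Pp(\Pi_k,\ell),\ \lfloor\ell/q-\sqrt n\rfloor\big\}\quad(1\le k\le q).
\]
We claim that $\sum_kF_k(\ell)\le\ell$. If $F_k(\ell)=\Pp(\Pi_k,\ell)$ for all $k$, this is Theorem~\ref{thm:popular}(a). Otherwise, by parts (c) and (d) of that theorem, the sum is at most $\ell-\sqrt n$ plus a modest quantity.

Each $F_k$ is the load of some profile. So Lemma~\ref{lem:hall} gives disjoint sets $X_0,\dots,X_q\subseteq H$ with $|X_k\cap[\ell]|\ge F_k(\ell)$. Realize the profiles of $\Pi_k$ inside $X_k$, and call the resulting sets \textbf{popular sets}.

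Next, split the agents into groups $N_1,\dots,N_q$ of size at most $\lceil n/q\rceil$. Each agent independently picks one of her $n$ bundles uniformly at random. If it is tight, its core is her \textbf{draw}. Otherwise she has no draw.

\begin{lemma}\label{lem:draws}
With positive probability, all of the following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item At most $\sqrt n$ agents have no draw.
\item For all $k$ and $\ell\le h$, the draws of $N_k$ have load at most $\ell/q+n^{0.6}$ at $\ell$.
\item For each request in $\Pi$ and each agent $i$ with $v_i(C)\le\eps n$, at least $n^{0.9}$ standard agents both value the request at $1-7\eps$ or more and have a draw worth at least $1-3\eps$ to $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:core}, the expected number in (a) is at most $g/\delta$, which is modest. Apply Markov's inequality.

The load in (b) has mean at most $\lceil n/q\rceil\ell/n\le\ell/q+3q$, and is a sum of independent terms in $[0,2q]$. Apply Hoeffding's inequality and a union bound.

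For (c), the cores of a standard agent miss only the tail and at most $G$ head items. Together they are worth at least $(1-2\eps)n$ to $i$. So those worth at least $1-3\eps$ to $i$ have total value at least $\eps n$. Each is worth at most $2q$, so there are at least $n/(2q^2)$ of them. By Theorem~\ref{thm:popular}(b), the number of agents in (c) has mean at least $n^{0.98}/(2q^2)$. A Chernoff bound and a union bound over at most $n^2$ pairs finish the proof.
\end{proof}

Fix such an outcome. In each group, list the elements of all draws in increasing order, with multiplicities. Discard every draw that supplies one of the first $\lceil2n^{0.6}\rceil$ entries. The remaining draws of $N_k$ have load at most $\max\{0,\ell/q-n^{0.6}\}\le|X_k\cap[\ell]|$. Realize them inside $X_k$, and call the resulting sets \textbf{private sets}. Each is worth at least $1-3\eps$ to its owner, and all but $n^{0.6+o(1)}$ agents own one.

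\subsection{Exchanging popular sets for private sets}

\begin{lemma}\label{lem:exchange}
For some $r\le n^{0.7}$, we can let $n-r$ agents keep their private sets, and realize the profiles of $r$ requests of $\Pi$ by disjoint sets of the other head items.
\end{lemma}
\begin{proof}
A popular set from $\Pi_1,\dots,\Pi_q$ is acceptable to a standard agent, so it costs at least $1-2g/n$. The private set of agent $i$ costs at least $y_i$. Thus Lemma~\ref{lem:count} applies to each of the two families, with $D\le n^{0.6+o(1)}$. Each $X_k$ with $k\ge1$ contains at most $\lceil n/q\rceil$ sets of either family. It follows that in such an $X_k$, the light sets of either family number $n/q\pm n^{0.6+o(1)}$, and cover all but $n^{0.6+o(1)}$ items of $X_k$.

Fix $k\ge1$. Divide the head into classes by cutting after each element that occurs in $\Pi_k$. Give a class with last item $e$ the weight $\min\{2,p(e)\}$. By Theorem~\ref{thm:popular}(d), and since $p(h)\ge\eps/3$, these weights have $W=O(q)$ in the notation of Lemma~\ref{lem:lattice}. The vector of class counts of a light set has norm at most $2$. By Lemma~\ref{lem:lattice}(b), there are a subfamily of the private sets and a subfamily of the popular sets in $X_k$ that have equal sizes and use equally many items from each class. They omit only $n^{0.6+o(1)}e^{O(q)}$ sets.

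Let the private sets of the first subfamily stay with their owners, and delete the requests of the second. The two subfamilies leave equally many items of $X_k$ uncovered in each class. A bijection preserving classes therefore moves all other popular sets of $X_k$ onto items not used by the kept private sets. They still realize their profiles, because every element of $\Pi_k$ is the last item of a class.

Do this for all $k\ge1$, leaving $\Pi_0$ in $X_0$. The number of deleted requests equals the number of kept private sets. The number of remaining requests is at most $n^{0.6+o(1)}e^{O(q)}\le n^{0.7}$.
\end{proof}

\subsection{The last agents and the tail}

\begin{proof}[Proof of Theorem~\ref{thm:restated}]
Lemma~\ref{lem:exchange} leaves $r$ unserved agents and $r$ requests. Pair them arbitrarily, and treat the unserved agents $i$ in turn.

Suppose $v_i(C)\le\eps n$. Lemma~\ref{lem:draws}(c) provides $n^{0.9}>2r$ standard agents for $i$ and her request. One of them, say $a$, kept her private set and has not been used at an earlier turn. Give that set to $i$, who values it at $1-3\eps$ or more. Give $a$ the request, that is, its popular set and its tail fraction. This is worth at least $1-7\eps$ to $a$.

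If instead $v_i(C)>\eps n$, give $i$ the fraction $2q/n$ of the tail. This is worth at least $2$ to her.

The tail fractions handed out sum to at most $1-\eps+2qr/n\le1$. Replace each positive fraction $\beta$ by the profile
\[
\big\{h+\lceil k/\beta\rceil:\ 1\le k\le\lfloor\beta|C|\rfloor\big\}.
\]
Its load at $h+\ell$ is $\lfloor\beta\ell\rfloor$. By Lemma~\ref{lem:hall}, all these profiles are realized by disjoint subsets of $C$. By~\eqref{eq:abel}, each agent loses at most her value for the first tail item. That value is below $\eps$ for a standard agent, and at most $1$ for an agent who was promised value $2$.

Every agent now has value at least $1-8\eps$. Any remaining items are distributed arbitrarily.
\end{proof}

\section{Concluding thoughts}\label{sec:end}

The version with agent redundancy follows by padding.

\begin{proof}[Proof of Corollary~\ref{cor:red}]
Add $d-n$ new items, each worth $\mu_i:=\mms(M,v_i,n)$ to agent $i$. In the enlarged instance with $d$ agents, the maximin share of $i$ is at least $\mu_i$. Apply Theorem~\ref{thm:main}. At least $n$ agents receive no new item, and each of them gets at least $(1-C_0/\log d)\mu_i$ from $M$.
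\end{proof}

We have determined the order of $1-\rho_n$ but not the leading constant, and our $C_0$ is large. The proof starts from exact MMS partitions, and we do not claim a polynomial-time algorithm. It also applies only to goods. The $\Omega(1/\log n)$ bound of~\cite{FG26c} holds for chores as well, and it is natural to ask whether it is tight there too.

\appendix

\section{Proof of the normalization lemma}\label{app:normal}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
If all maximin shares are zero, there is nothing to prove. Otherwise, give each agent whose share is zero the valuation of an agent whose share is positive. By scaling and then lowering values, we may assume that each agent has a partition into $n$ parts worth exactly $1$ each.

We use the ordering reduction of~\cite{BL16}: if each agent's values are sorted into nonincreasing order, then any allocation of the sorted instance yields an allocation of the original one in which no agent gets less. Sort the instance, and call an item \emph{small} for an agent if she values it at $\eps$ or less. While $m>2nq+1$, each of the last two items is worth at most $\eps/2$ to everyone. Merge them into one item and sort again. This establishes (i). For each agent it preserves the values of the items that are not small, and the total value of the small items.

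{\bf Small items.} Fix an agent, with valuation $v$. Her original partition distributes the items that are not small among $n$ parts. It also prescribes, for each part, the value that the part needs from small items. Give each part in turn the longest initial interval of the remaining small items whose value does not exceed its need. Each part gains one interval and falls short by at most $\eps$.

{\bf Slots.} Write $q=s^4$. A part has at most $s^2$ items worth more than $s^{-2}$, and we leave these in place. Call the items with values in $(\eps,s^{-2}]$ \emph{medium}. Divide them by value into at most $s^3$ \emph{ranges}, each of width at most $s^{-5}$. Divide the medium items of each part into \emph{slots}, each consisting of at most $s$ items from one range. A part has at most $q$ medium items, so it needs at most $s^3+q/s=2s^3$ slots. Replacing the contents of a slot by equally many items of its range, even fractionally, changes its value by at most $s\cdot s^{-5}=\eps$.

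We will reassign the medium items so that every slot is an interval and every part loses at most $\eps$. We may assume that their values are distinct. The general case follows by perturbing the values and taking a limit, since there are finitely many assignments.

Consider the fractional assignments of each range to its slots that preserve the size of every slot and the value of every part. Choose one maximizing the sum of squares of the slot values. Say that two slots of a range \emph{cross} if each holds a positive amount of an item strictly earlier than some item of which the other holds a positive amount. A small amount of value can be moved between crossing slots, in either direction, by swapping fractions of items. Call the connected components of the crossing relation \emph{blocks}. A small amount of value can then be moved between any two slots of a block, leaving the values of all other slots unchanged.

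{\bf Blocks are intervals.} If two slots of a range do not cross, then one of them \emph{precedes} the other: its last item is no later than the other's first item. They cannot precede each other, since each has size at least $1$. If $S_1$ precedes $S$ and $S$ precedes $S_2$, then $S_1$ precedes $S_2$, so $S_1$ and $S_2$ do not cross. It follows that the blocks of a range are linearly ordered by precedence. Their sizes are integers, so each block occupies exactly an interval of items.

{\bf Rounding along a forest.} Form a bipartite multigraph on the parts and the blocks, with one edge for each slot. If it had a cycle, we could move a small amount of value around the cycle in either direction, preserving the value of every part. One of the two directions would increase the sum of squares. So the graph is a forest.

Root each tree at a part. In each block, give the slot of the parent part the earliest items of the block, and give the other slots consecutive intervals after it. The parent's slot does not lose value. Each part is a child of at most one block, so it loses at most $\eps$ in total.

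Each part is now worth at least $1-2\eps$, and is a union of at most $s^2+2s^3+1\le4q^{3/4}$ intervals. If a part is worth more than $2$, remove its last items until it is not. This proves (ii).
\end{proof}

\section{Proof of the lemma on integer vectors}\label{app:lattice}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Append to every vector a new coordinate with entry $1$ and weight $1$. The norms are now at most $3$, the sum of a multiset records its size, and $W$ changes by at most a constant factor. Each weight contributes at least $\ln2$ to $W$, so the dimension is $O(W)$. For every $R\ge0$, the number of integer vectors of norm at most $R$ is at most
\begin{equation}\label{eq:ball}
e^{R/10}\prod_j\sum_{z\in\Z}e^{-\omega_j|z|/10}\le e^{R/10}\prod_j\Big(1+\frac{20}{\omega_j}\Big)\le e^{R/10+O(W)}.
\end{equation}

(a) Consider the multisets that use only vectors of $\mathcal V$ and have the same sum as $\mathcal V$. There are finitely many. Choose the one whose list of multiplicities is lexicographically largest, and suppose it uses $k$ distinct vectors. If two different subsets of these $k$ vectors had the same sum, we could exchange one subset for the other in either direction. One direction would increase the list, a contradiction. So the $2^k$ subset sums are distinct, and they have norm at most $3k$. By~\eqref{eq:ball}, $2^k\le e^{3k/10+O(W)}$, and hence $k=O(W)$.

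(b) We use the Steinitz lemma in the form of~\cite{GS80}: in any normed space of dimension $d$, vectors of norm at most $1$ with sum zero can be ordered so that all partial sums have norm at most $d$.

Take the vectors of $\mathcal V$ together with the negatives of those of $\mathcal V'$, and remove a maximal sub-multiset with sum zero. It suffices to show that at most $(D+1)e^{O(W)}$ vectors remain. No nonempty sub-multiset of the remaining vectors has sum zero, and their sum has $\ell_1$-norm at most $2D$.

Add at most $2D$ signed standard basis vectors to make the total zero, and order all the vectors by the Steinitz lemma. The partial sums have norm $O(W)$, so by~\eqref{eq:ball} they take $e^{O(W)}$ values. The added vectors cut the order into at most $2D+1$ runs. Within a run the partial sums are distinct, so each run has length $e^{O(W)}$.
\end{proof}

\end{document}
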